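\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GG}{\mathbb G}
\newcommand{\HH}{\mathbb H}
\newcommand{\KK}{\mathbb K}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\CC}{\mathcal C}
\newcommand{\A}{\mathcal A}
\newcommand{\I}{\mathcal I}
\newcommand{\EE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\n}{\mathbf n}
\newcommand{\g}{\mathsf g}
\newcommand{\p}{\mathsf p}
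\newcommand{\z}{\mathfrak z}
\newcommand{\m}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\es}{\emptyset}
\newcommand{\ind}{\mathbf 1}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[The critical $\Phi^4_4$ model and the free field]{The critical $\Phi^4_4$ model converges to the free field at every coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the critical lattice approximations of the $\Phi^4_4$ measure
$$d\rho(u)=\frac1Z\exp\Big(-\frac\lambda4\int_{\R^4}|u|^4dx-\frac12\int_{\R^4}|\nabla u|^2dx\Big)du .$$
We prove that, for every value of the coupling constant, and also for the Ising model, the critical two-point function on $\Z^4$ is asymptotic to $A|x|^{-2}$ with $A>0$. Hence the wave function renormalisation is finite, and the approximations converge to a non-zero multiple of the Gaussian free field. This was known only for small coupling.

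The proof shows that the field has a mean value property at scale $R$, up to an error $(\log R)^{-4/5}$ in the Osterwalder--Schrader norm. The error is caused by intersections of random currents. By reflection positivity it has to be paid at both ends of a current, which makes its effect summable over the dyadic scales.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the $\Phi^4_4$ measure, formally given by
\begin{equation}\label{Phi}
d\rho=\frac1Z\exp\Big(-\frac\lambda4\int_{\R^4}|u|^4dx-\frac12\int_{\R^4}|\nabla u|^2dx\Big)du ,
\end{equation}
where $\lambda>0$ is arbitrary and no symmetry is imposed on $u$. Our aim is to identify the limit of its lattice approximations when only the mass is renormalised.

\subsection{Background}

Oh, Tolomeo, Tzvetkov, and Wang \cite{OTTW} recently showed that \eqref{Phi}, restricted to radial functions on a ball, has non-Gaussian limit points in every dimension. Without symmetry the picture is different. Scaling limits of the lattice models are Gaussian, as proved by Aizenman \cite{Aiz} and Fr\"ohlich \cite{Fro} for $d\ge5$, and by Aizenman and Duminil-Copin \cite{ADC} for $d=4$; see also \cite{Pan}.

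The theorem of \cite{ADC} concerns the field divided by its own standard deviation. It does not give the covariance of the limit, and it does not compare this normalisation with the one in \eqref{Phi}. To our knowledge, the best bounds on the critical two-point function $S$ at arbitrary coupling are
\begin{equation}\label{known}
\frac{c}{|x|^2\log|x|}\le S(x)\le\frac C{|x|^2},\qquad |x|\ge2 .
\end{equation}
The upper bound is the infrared bound of \cite{FSS}, and the lower bound is due to Duminil-Copin and Panis \cite{DP}. These bounds leave open the possibility that the approximations of \eqref{Phi} collapse to $u=0$.

For small coupling, the asymptotics of $S$ follow from the rigorous renormalisation group \cite{GK,FMRS,ST}; see also \cite{BBS}. For $d\ge5$, the lace expansion gives the asymptotics at small coupling \cite{Sak,BHH}, and \cite{DP} gives matching bounds at every coupling.

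\subsection{Lattice models and main results}

Let $\nu$ be either $e^{-\frac\lambda4\phi^4-\frac b2\phi^2}d\phi$, with $\lambda>0$ and $b\in\R$, or the Ising measure $\delta_{-1}+\delta_1$. For finite $\Lambda\subset\Z^4$, consider the probability measure proportional to
$$\exp\Big(\beta\sum_{\{x,y\}\subset\Lambda,\ x\sim y}\phi_x\phi_y\Big)\prod_{x\in\Lambda}\nu(d\phi_x).$$
Let $\jb\cdot_\beta$ be its limit as $\Lambda\uparrow\Z^4$, and let $\beta_c$ be the critical point. Set $S_\beta(x)=\jb{\phi_0\phi_x}_\beta$ and $S=S_{\beta_c}$. We write $|x|$ for the supremum norm, $|x|_2$ for the Euclidean norm, and $\jb x=1+|x|$.

\begin{theorem}[Two-point function]\label{THM:main}
For each such $\nu$, there exists $A>0$ such that
$$\lim_{|x|\to\infty}|x|_2^2\,S(x)=A .$$
\end{theorem}

Set $u_n(x)=n\sqrt{\beta_c}\,\phi_{nx}$ for $x\in n^{-1}\Z^4$. In the quartic case, the law of $u_n$ is the lattice version of \eqref{Phi}, with coupling constant $\lambda/\beta_c^2$ and the critical mass counterterm.

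\begin{theorem}[Convergence to the free field]\label{THM:GFF}
For every $f\in C_c^\infty(\R^4)$, the variables $n^{-4}\sum_xf(x)u_n(x)$ converge in law, as $n\to\infty$, to a centred Gaussian with variance $4\pi^2\beta_cA\,\jb{f,(-\Delta)^{-1}f}_{L^2}$.
\end{theorem}

The Gaussian character of the limit is taken from \cite{ADC}. What is new is that the limit exists, is not zero, and has the free covariance.

\begin{remark}
We treat one-component fields at the critical point in infinite volume. Massive limits, boundary conditions, and the logarithmic corrections to the susceptibility are not addressed.
\end{remark}

\subsection{Strategy}\label{SUB:strategy}

We call a measure on $\Z^4$ \emph{symmetric} if it is invariant under permutations and sign changes of the coordinates. An integer $R$ is \emph{$M$-regular}, with constant $\z>0$, if
\begin{equation}\label{regular}
S(x)\le\frac{M\z}{|x|^2}\ \text{ for }|x|\ge R^{\frac1{400}},\qquad S(x)\ge\frac{\z}{M|x|^2}\ \text{ for }R^{\frac1{400}}\le|x|\le R .
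\end{equation}
Most of the paper is devoted to the following estimate.

\begin{proposition}[Mean value property]\label{PROP:MV}
Let $R\ge R_0(M)$ be $M$-regular. There is a symmetric probability measure $\p$ on $\{R\le|x|\le2R\}$ such that $K=(\delta_0-\p)*(\delta_0-\p)*S$ satisfies
$$K(10Re_1)\le C_M(\log R)^{-\frac85}\,\z R^{-2}.$$
\end{proposition}

It implies that the flux of $S$ through a hyperplane loses a fraction $O((\log R)^{-6/5})$ at scale $R$. This is summable over dyadic $R$, so the flux has a positive limit.

To construct $\p$, we follow a random current from the origin and stop it at distance about $R$. The remaining current feels the explored path in two ways. The part near the tip only multiplies the field by a constant. This follows from our first ingredient, a mixing property with an error smaller than any power of $1/\log R$. The idea of decoupling a current by switching at intermediate points is from \cite{ADC}. We obtain the much smaller error by a regeneration argument, in the spirit of the splitting of Markov chains \cite{Num}.

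The rest of the explored path matters only if it is hit. Our second ingredient bounds the probability of this by $(\log R)^{-4/5}$. As for random walks \cite{Law} and in \cite{ADC}, the reason is that intersections come in large clumps.

A probability of this size is not summable. The third ingredient is a one-sided inequality showing that the squared norm of the error only counts clusters which hit both the path and its mirror image.

\medskip
Section~\ref{SEC:pre} collects the tools, and Section~\ref{SEC:apriori} contains a priori estimates on clusters. The three ingredients are proved in Sections~\ref{SEC:mix}, \ref{SEC:int}, and~\ref{SEC:MV}. The theorems are deduced in Section~\ref{SEC:proof}.

\section{Preliminaries}\label{SEC:pre}

\subsection{Two-point function estimates}

Besides \eqref{known}, we use the following published results, all valid for both models.
\begin{itemize}
\item $S$ is non-increasing in each $|x_i|$, and $S(y)\ge S(x)$ if $4|y|\le|x|$; see \cite{MMS} and \cite[Section~5]{ADC}.
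\item For $\beta_c/2\le\beta<\beta_c$, let $L(\beta)$ be the sharp length of \cite{DP}. Its definition and the Simon--Lieb inequality give $S_\beta(x)\le Ce^{-c|x|/L(\beta)}$. By \cite{DP}, the lower bound in \eqref{known} holds for $S_\beta$ when $2\le|x|\le cL(\beta)$.
\item $\sum_xS_{(1-\tau)\beta_c}(x)\le C|\log\tau|/\tau$ for $0<\tau\le\frac12$; see \cite{AG}.
\end{itemize}
The last two give $L^2/\log L\le C|\log\tau|/\tau$, and hence
\begin{equation}\label{decay}
S_{(1-\tau)\beta_c}(x)\le C\exp\big(-c|x|\sqrt\tau/|\log\tau|\big).
\end{equation}

\subsection{Reflection positivity and the flux}

Let $v$ be one of $\pm e_i$, $\pm e_i\pm e_k$ ($i\ne k$). The state is reflection positive for every lattice reflection with normal $v$; see \cite{FILS}. Translation by $v$ is the product of two consecutive such reflections. It therefore acts as a positive contraction on the Osterwalder--Schrader space. Write $D_af(x)=f(x+a)+f(x-a)-2f(x)$.

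\begin{lemma}\label{LEM:der}
Let $\mu$ be a symmetric signed measure on $\{|x|\le2R\}$, $R\ge0$, and let $K=\mu*\mu*S$. For $h\ge1$ and $|x|\ge C(R+h)$,
$$|D_{he_i}K(x)|\le\frac{Ch^2}{|x|^2}\sup_{|y|\ge c|x|}|K(y)| .$$
Moreover, $|S(x+e_i)-S(x)|\le C\jb x^{-3}$.
\end{lemma}

\begin{proof}
Suppose that $x\cdot v\ge10R+2$, and reflect in a hyperplane about halfway between $0$ and $x$. The spectral theorem and the Cauchy--Schwarz inequality give $K(x+nv)=\int_0^1s^nd\varsigma(s)$ for $n\ge0$, where $\varsigma$ has total variation at most $\sup_{|y|\ge x\cdot v/2-1}|K(y)|$. This proves the bound for $D_{hv}K(x)$ whenever $x\cdot v\ge|x|/2$, and in particular the lemma when $|x_i|\ge|x|/2$.

Otherwise, take $a=he_i$ and $a'=\pm he_k$ with $x\cdot a'=h|x|$, and use
$$2D_aK(x)=D_{a'+a}K(x)+D_{a'-a}K(x)-D_{a'}K(x+a)-D_{a'}K(x-a).$$
First differences are treated in the same way, writing $a=(a'+a)-a'$.
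\end{proof}

Write $x=(t,x_\perp)$, and define the flux
$$\Phi(t)=\sum_{x_\perp\in\Z^3}\big(S(t,x_\perp)-S(t+1,x_\perp)\big),\qquad t\ge0 .$$
The terms are non-negative. Since $2S(t,x_\perp)=2S(0,x_\perp)+D_{te_1}S(0,x_\perp)$, the sum converges by Lemma~\ref{LEM:der}. Inserting a Fej\'er weight in $x_\perp$ turns it into a Hausdorff moment sequence. Removing the weight, we get
\begin{equation}\label{flux}
\Phi(t)=\int_{[0,\infty]}e^{-t\xi}d\varrho(\xi)
\end{equation}
for a finite positive measure $\varrho$. Let $Q(r)=\sup_{|x|\ge r}|x|^2S(x)$.

\begin{lemma}\label{LEM:flux}
For $t\ge1$ and $a\ge C$,
$$Q(4t)\le C\Phi(t),\qquad\Phi(2t)\le Ca^3t^2S(te_1)+Ca^{-1}Q(t).$$
\end{lemma}

\begin{proof}
Choose $x$ with $|x|=n\ge4t$ and $n^2S(x)\ge Q(4t)/2$. For $|x_\perp|\le n/4$, we have $S(\lfloor n/4\rfloor,x_\perp)\ge S(x)$ and $S(2n,x_\perp)\le S(x)/2$. As $\Phi$ is non-increasing, $2n\Phi(t)\ge cn^3S(x)$, which is the first bound.

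Next, $t\Phi(2t)\le\sum_{x_\perp}(S(t,x_\perp)-S(2t,x_\perp))$. The terms with $|x_\perp|\le at$ are at most $S(te_1)$. The others are at most $Ct^2Q(t)|x_\perp|^{-4}$ by Lemma~\ref{LEM:der}.
\end{proof}

\subsection{Random currents}

Let $\HH$ be a finite graph with Ising spins $\s$ and couplings $J_e\ge0$. We write $\HH'\le\HH$ if $\HH'$ has smaller couplings. The graph $\HH\setminus E$ is obtained by deleting the edges of $E$, or the edges touching $E$ if $E$ is a set of vertices. A vertex set \emph{covers} an edge set if it contains an endpoint of each edge.

A current $\n$ assigns an integer $\n_e\ge0$ to each edge. Its weight is $\prod_eJ_e^{\n_e}/\n_e!$, and $\partial\n$ is its set of vertices of odd degree. Let $\cZ_\HH(T)$ be the total weight of $\{\partial\n=T\}$, and $\cZ_\HH=\cZ_\HH(\es)$. Let $\ZZ^T_\HH$ be the weight on $\{\partial\n=T\}$ divided by $\cZ_\HH$. Its total mass is $\jb{\s_T}_\HH$.

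We write $xy=\{x\}\sd\{y\}$, $G_\HH(x,y)=\jb{\s_x\s_y}_\HH$, and $\ZZ^{T,T'}=\ZZ^T\otimes\ZZ^{T'}$. The normalised measures are denoted by $\PP$. For a pair of currents, $\n$ is their sum, connections refer to $\n$, and $\CC$ is the cluster of the sources (of $x$, if the sources are $xx$). The switching lemma \cite{Aiz,ADC} states that
\begin{equation}\label{switch}
\ZZ^{T,T'}[f(\n)]=\ZZ^{T\sd T',\es}\big[f(\n)\,\ind\{\text{each cluster meets $T'$ an even number of times}\}\big].
\end{equation}

Let $W_E=\exp(-\sum_{e\in E}J_e\s_e)$, so that $\jb{W_E}_\HH=\cZ_{\HH\setminus E}/\cZ_\HH$. By Griffiths' inequality this is decreasing in the couplings. Hence
$$\alpha(E,E')=\frac{\jb{W_E}_{\HH\setminus E'}}{\jb{W_E}_\HH}=\frac{\cZ_{\HH\setminus(E\cup E')}\,\cZ_\HH}{\cZ_{\HH\setminus E}\,\cZ_{\HH\setminus E'}}$$
is at least $1$ and is increasing in both sets. The next lemma collects standard manipulations; part (iv) is from the appendix of \cite{ADC}.

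\begin{lemma}\label{LEM:RC}
{\rm(i)} We have $\ZZ^{xy,\es}[f(\n)\ind_{v\in\CC}]=\ZZ^{xv,vy}[f(\n)]$. For an edge $e=\{e^-,e^+\}$,
$$\ZZ^{xy,\es}[\n_e\ind_{e\subset\CC}]\le2J_e\sum_\pm G_\HH(x,e^\mp)G_\HH(e^\pm,y).$$

\noindent{\rm(ii)} If $\HH'\le\HH$ and $f\ge0$ depends only on $\CC$ and the currents in it, then
$$\ZZ_\HH^{xy,\es}\Big[f\prod_{e\subset\CC}(J'_e/J_e)^{\n_e}\Big]\le\ZZ_{\HH'}^{xy,\es}[f].$$
In particular, $(G_\HH-G_{\HH\setminus E})(x,y)\le\ZZ_\HH^{xy,\es}[\CC\cap X\ne\es]$ if $X$ covers $E$.

\noindent{\rm(iii)} If $X,X'$ cover the disjoint sets $E,E'$, then $\alpha(E,E')^2\,\PP^{\es,\es}[X\not\lr X']\le1$. If $\HH\setminus E'\le\HH'\le\HH$ and $f\ge0$ depends only on the current in $E$, then $\ZZ^T_{\HH'}[f]\le\alpha(E,E')\,\ZZ_\HH^T[f]$.

\noindent{\rm(iv)} For a vertex set $X$, the event $H=\{\CC\cap X\ne\es\}$ satisfies
$$\PP^{vx,\es}[H]\le\PP^{vx,vy}[H]\le\PP^{vx,\es}[H]+\PP^{vy,\es}[H].$$

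\noindent{\rm(v)} Call $e$ \emph{pivotal} if $\n_e=1$ and deleting $e$ separates $x$ from $y$. Then $J_e\partial_{J_e}G_\HH(x,y)=\ZZ^{xy,\es}[e\text{ pivotal}]$. If $f$ is a function of the cluster of $y$ after this deletion, then
$$\ZZ^{xy,\es}_\HH[f;\,e\text{ pivotal}]=J_e\sum_\pm\ZZ_\HH^{xe^\mp,\es}\Big[\ind_{e^\pm,y\notin\cK}\,\ZZ^{e^\pm y,\es}_{\HH\setminus\cK}[f]\Big],$$
where $\cK$ is the cluster of $x$.
\end{lemma}

\begin{proof}
(i) The identity is \eqref{switch}. Removing one unit from either current on $e$ produces a factor $J_e$ and sources at $e^\pm$. Then $x$ is connected to $e^-$ or $e^+$, and \eqref{switch} gives the bound.

(ii) The weight of a given cluster is the weight of its currents times $(\cZ_{\HH\setminus\CC}/\cZ_\HH)^2$. The latter factor is decreasing in the couplings.

(iii) Fix the union of the clusters meeting $X$, and suppose that it avoids $X'$. By the same formula, deleting $E'$ multiplies its probability by at least $\alpha(E,E')^2$. This gives the first claim. The weight of a given restriction $\n_0$ to $E$ is the weight of $\n_0$ times $\jb{W_E}_\HH\jb{\s_{T\sd\partial\n_0}}_{\HH\setminus E}$. This gives the second.

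(iv) Let $\bar X$ be the union of the clusters meeting $X$, and $r_x=\ind_{v\notin\bar X}G_{\HH\setminus\bar X}(v,x)/G_\HH(v,x)\in[0,1]$. Then $\PP^{vx,\es}[H^c]=\E^{\es,\es}[r_x]$ and $\PP^{vx,vy}[H^c]=\E^{\es,\es}[r_xr_y]$.

(v) By \eqref{switch}, $\partial_{J_e}G_\HH(x,y)=\ZZ^{xy\sd e,\es}[e^-\not\lr e^+]$. Now add one unit on $e$, and condition on $\cK$.
\end{proof}

\section{A priori estimates}\label{SEC:apriori}

\subsection{Setting}

In Sections~\ref{SEC:apriori}--\ref{SEC:MV}, we fix a large $M$-regular $R$. Constants may depend on $M$ and $\nu$, and radii are rounded to integers. Set
$$j=\log R,\qquad m=(\log j)^6,\qquad\ell=R^{\frac1{100}},\qquad\eta=j^{-\frac45}.$$
By \eqref{known}, $c/j\le\z\le C$. We write $\eps$ for any quantity which is $O(j^{-n})$ for every $n$, and $\eps_*$ for any quantity which is $O(e^{-cj^{1/3}})$. Thus $j^C\eps=\eps$ and $e^{Cm}\eps_*=\eps_*$.

We reduce the quartic model to an Ising model as in \cite{SG}. After rescaling $\phi$, assume $\lambda=\frac13$. Replace each site of a box $\Lambda$ by $\kappa^2$ vertices. Two vertices over the same site have coupling $\kappa^{-2}(1-b/\kappa)$. Two vertices over adjacent sites have coupling $\beta_c\kappa^{-3}$, and we call these edges \emph{bonds}. As $\kappa\to\infty$, the variables $\kappa^{-3/2}\sum_{v\text{ over }x}\s_v$ converge to $\phi_x$, with their moments. For the Ising model, take $\kappa=1$.

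Call this graph $\GG$, and put $G=G_\GG$. The total coupling at a vertex is at most $C$, and the total coupling between adjacent sites is $\beta_c\kappa$. Distances between vertices are those between their sites. The ball of radius $r$ around $z$ is $B(z,r)$, and $B(r)=B(0,r)$. Taking first $\Lambda\supset B(R^4)$ and then $\kappa$ large, we ensure that, for $v\ne w$,
\begin{equation}\label{approx}
\kappa G(v,w)\le2S(v-w),\qquad|\kappa G(v,w)-S(v-w)|\le R^{-100}\ \text{ if }v,w\in B(R^3).
\end{equation}
We also require the first bound at $(1-\tau)\beta_c$ for the finitely many $\tau$ used below. All constants are independent of $\Lambda$ and $\kappa$.

Let $\g(v,w)=\ind_{v=w}+\kappa^{-1}\jb{v-w}^{-2}$. In $B(R^3)$, \eqref{known} and Lemma~\ref{LEM:der} give
\begin{equation}\label{Greg}
\frac cj\,\g\le G\le C\g,\qquad\frac{G(w',x)}{G(w,x)}=1+O\Big(\frac{j\jb{w-w'}}{|w-x|}\Big)\ \text{ if }\jb{w-w'}\le\tfrac12|w-x| .
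\end{equation}

\subsection{Crossing estimates}

\begin{lemma}\label{LEM:cross}
Let $\HH\le\GG$ and $R^{1/300}\le r\le r'\le R^3$.

\noindent{\rm(a)} If $x,y\notin B(z,4r)$, then $\ZZ_\HH^{xy,\es}[\CC\cap B(z,r)\ne\es]\le j^C\kappa^{-1}r^2|x-z|^{-2}|y-z|^{-2}$.

\noindent{\rm(b)} If $x,y\in B(z,r/4)$, then $\ZZ_\HH^{xy,\es}[\CC\not\subset B(z,r)]\le j^C\kappa^{-1}r^{-2}$.

\noindent{\rm(c)} $\PP_\HH^{\es,\es}[B(z,r)\lr B(z,r')^c]\le j^C(r/r')^2$.
\end{lemma}

\begin{proof}
Let $\Sigma=B(z,2r)\setminus B(z,r)$ and $\tau=j^6r^{-2}$. Multiply the couplings of the bonds in $\Sigma$ by $1-\tau$, and call the result $\HH_\tau$. Let $w$ be within distance $1$ of the middle sphere of $\Sigma$. The Simon--Lieb inequality \cite{Lieb} in $B(w,r/4)$ and \eqref{decay} give
\begin{equation}\label{massive}
G_{\HH_\tau}(w,x)\le e^{-cj^2}\g(w,x),\qquad x\notin\Sigma .
\end{equation}
Let $n(\CC)$ be the sum of $\n_e$ over the bonds of $\CC$ in $\Sigma$. We use
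$$1\le\tau n(\CC)+(1-\tau)^{n(\CC)} .$$

In (a), the first term contributes at most $C\tau\kappa r^4\g(x,z)\g(y,z)$, by Lemma~\ref{LEM:RC}(i). By Lemma~\ref{LEM:RC}(ii), the second contributes at most the weight, in $\HH_\tau$, of the event that $\CC$ uses a bond at the middle sphere. This is smaller, by Lemma~\ref{LEM:RC}(i) and \eqref{massive}. Part (b) is the same, with $r/2$ in place of $r$.

For (c), we may assume $r'\ge8r$. Sum the same inequality over the crossing clusters. For a bond $e$ in $\Sigma$,
$$\E^{\es,\es}[\n_e;\,e\lr B(z,r')^c]=2J_e\,\ZZ^{e^-e^+,\es}[\CC\not\subset B(z,r')].$$
By (b), the first term contributes at most $j^C\tau r^4r'^{-2}$. The second is at most $e^{-cj^2}$, by \eqref{massive} as before.
\end{proof}

Under $\ZZ_\HH^{xy,\es}$ or $\ZZ_\HH^{xv,vy}$, and given $\CC$, the currents outside $\CC$ are sourceless in $\HH\setminus\CC$. Hence, conditionally on $\CC$, a vertex $w\notin\CC$ satisfies
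\begin{equation}\label{spur}
\PP[w\lr B(w,r)^c]\le\frac{j^C}{\kappa r^2},\qquad\PP[w\lr B(z,r)]\le\frac{j^Cr^2}{\kappa|w-z|^4}\ \text{ if }|w-z|>4r .
\end{equation}

\subsection{Exponential moments}

\begin{lemma}\label{LEM:exp}
For $\HH\le\GG$, $R^{1/200}\le r\le R^2$, and all $x,y,z$,
$$\ZZ_\HH^{xy,\es}\Big[\exp\Big(\frac{c\,\#(\CC\cap B(z,r))}{\kappa\z r^2}\Big)\Big]\le C\g(x,y).$$
\end{lemma}

\begin{proof}
Let $\omega(w)=(1+|w-z|/r)^{-3}$ and $V=\delta\omega/(\kappa\z r^2)$, where $\delta$ is a small constant. In matrix notation, we claim that
\begin{equation}\label{Kato}
GV\g\le C\delta\g,\qquad\sum_w\g(v,w)V(w)\,(GV\g)(v,w)\le C\delta V(v).
\end{equation}
By \eqref{regular}, $G(v,w)\le C\z\kappa^{-1}\jb{v-w}^{-2}+C\g(v,w)\ind_{|v-w|\le\sqrt r}$. Consider the first term, with the off-diagonal part of $\g$. The first bound then follows from
$$\jb{v-x}^{-2}\jb{x-w}^{-2}\le C\jb{v-w}^{-2}\big(\jb{v-x}^{-2}+\jb{x-w}^{-2}\big),\qquad\sum_{x\in\Z^4}\jb{v-x}^{-2}\omega(x)\le Cr^2 .$$
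The second follows from the Hardy--Littlewood--Sobolev inequality, since $\|\jb{v-\cdot}^{-2}\omega\|_{\ell^{4/3}(\Z^4)}^2\le Cr^2\omega(v)$. The remaining terms add at most $\delta r^{-1/2}(\omega(v)+\omega(w))\g(v,w)$ to $GV\g$, which is harmless in both bounds.

Take two copies $\s,\s'$ of the model on $\HH$, and couple $\s_w$ to $\s'_w$ with strength $sV(w)$, $0\le s\le1$. Let $G_s^{11}$ and $G_s^{12}$ be the two-point functions within and between the copies, and let $H_s$ be their sum. Lebowitz' inequality \cite{Leb} gives $\partial_sH_s\le H_sVH_s$, so $H_s\le\sum_{n\ge0}(G_\HH V)^nG_\HH$. As $G_s^{11}\ge G_\HH$, we get $G_s^{11}\le C\g$ and $G_s^{12}\le CGV\g$.

For a vertex set $X$, let $\Xi(X)=\jb{\exp\sum_{w\notin X}V(w)\s_w\s'_w}$ for two independent copies on $\HH\setminus X$. Expanding the exponential and using \eqref{switch}, we find that $\Xi(X)$ is the expectation of $\prod_\cK\cosh V(\cK)$, taken over the clusters outside $X$ of a sourceless pair. The same computation with sources $xy$, followed by conditioning on $\CC$, gives
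$$G_1^{11}(x,y)=\ZZ_\HH^{xy,\es}\big[\cosh V(\CC)\ \Xi(\CC)/\Xi(\es)\big].$$
Differentiate $\log\Xi$ in $s$, and apply Lemma~\ref{LEM:RC}(i),(ii) in the doubled graph. We obtain
$$\log\frac{\Xi(\es)}{\Xi(X)}\le2\int_0^1\sum_{v\in X}\sum_wV(w)G_s^{11}(w,v)G_s^{12}(v,w)\,ds\le C\delta V(X).$$
For small $\delta$, it follows that $\ZZ_\HH^{xy,\es}[e^{V(\CC)/2}]\le C\g(x,y)$.
\end{proof}

\section{Mixing property}\label{SEC:mix}

\begin{proposition}\label{PROP:mix}
Let $r\ge R^{1/200}$, $\m\ge m$, $re^\m\le R$, and $o\in B(20R)$. There is a probability measure $\pi$ on the currents in $B(o,r)$ with the following property. Let $y\in B(R^2)\setminus B(o,re^\m)$, and let $\HH\le\GG$ agree with $\GG$ in $B(o,re^\m)$. Let $\n_{\rm in}$ be the current in $B(o,r)$, and $\n_{\rm out}$ the current on the edges not contained in $B(o,re^\m)$. Then, for $|f|\le1$,
$$\Big|\ZZ_\HH^{oy}\Big[f(\n_{\rm in},\n_{\rm out})-\int f(\cdot,\n_{\rm out})\,d\pi\Big]\Big|\le j^Ce^{-c\m^{1/3}}G(o,y).$$
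The measure $\pi$ does not depend on $\Lambda$. It is covariant under the symmetries of the lattice and under permutations of the vertices over a site.
\end{proposition}

\begin{proof}
Let $t=\m^{1/3}$ and $q=\lfloor c_0t^2\rfloor$, where $c_0$ is a small constant. Set $r_i=re^{4ti}$ for $0\le i\le2q$, so that $r_{2q}\le re^{\m/2}$. All balls are centred at $o$. Until Step 4, $\HH=\GG$.

\smallskip\noindent
\emph{Step 1: Regeneration weights.}
Let $\EE_0$ be the set of edges in $B(o,r_0)$. Let $\EE_i$ consist of the edges in $B(o,r_i)$ which are not in $B(o,r_{i-1})$, and let $\EE_{2q+1}$ be the rest. A subscript $i$ refers to the graph $\EE_i$, and $[i,i']$ to $\EE_i\cup\dots\cup\EE_{i'}$. Let $T_i=\{o\}\sd\partial(\n|_{[0,i]})$. This is an odd subset of the sphere of radius $r_i$. With $T_{-1}=\{o\}$ and $T_{2q+1}=\{y\}$, the law of $(T_i)$ under $\PP^{oy}$ is proportional to $\prod_i\cZ_i(T_{i-1}\sd T_i)$.

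For $1\le i\le2q$, let $\rho_i=r_{i-1}e^{2t}$. Let $V_i$ be the multiple of $\ind\{\rho_i\le|w-o|\le2\rho_i\}$ with $\sum_wV_i(w)\kappa^{-1}S(w-o)=1$. By \eqref{regular}, $V_i\le C/(\kappa\z\rho_i^2)$. Define
$$N_i=\sum_wV_i(w)\frac{\cZ_i(T_{i-1}\sd w)\,\cZ_i(w\sd T_i)}{\cZ_i\ \cZ_i(T_{i-1}\sd T_i)} .$$

Let $I=\{i_1<\dots<i_k\}$. Multiplying the law of $(T_i)$ by $\prod_{i\in I}N_i$ cuts the current at points $w_1,\dots,w_k$. The result consists of independent currents with sources $ow_1,w_1w_2,\dots,w_ky$ in the graphs $[0,i_1],[i_1,i_2],\dots,[i_k,2q+1]$. The points carry the weight
\begin{equation}\label{chain}
\prod_aV_{i_a}(w_a)\cdot\frac{G_{[0,i_1]}(o,w_1)\cdots G_{[i_k,2q+1]}(w_k,y)}{G(o,y)}\cdot\frac{\cZ_{[0,i_1]}\cdots\cZ_{[i_k,2q+1]}}{\cZ_\GG\prod_a\cZ_{i_a}} .
\end{equation}

Put $\epsilon=j^Ce^{-ct}$. The last factor in \eqref{chain} is a product of $k$ terms $1/\alpha$, each taken between the two sides of an annulus $\EE_{i_a}$. Each is $1+O(\epsilon)$, by Lemmas~\ref{LEM:RC}(iii) and~\ref{LEM:cross}(c). By Lemmas~\ref{LEM:RC}(ii) and~\ref{LEM:cross}(a),(b), and by \eqref{Greg}, each two-point function in the numerator, with outer point $w$, equals $G(o,w)(1+O(\epsilon))$.

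Consequently, $\E\prod_{i\in I}N_i=1+O(q\epsilon)$. If $k\ge2$, the weighted law of $(T_0,T_{2q})$ is within $O(q\epsilon)$ of a product $a_{i_1}\otimes b_{i_k}$ of probability measures. Here $a_i$ is the law of $T_0$ under $\sum_wV_i(w)\kappa^{-1}S(w-o)\PP^{ow}_{[0,i]}$, and $b_i$ is defined likewise from $\PP^{wy}_{[i,2q+1]}$.

\smallskip\noindent
\emph{Step 2: Truncation.}
We claim that, for $i\in I$,
\begin{equation}\label{trunc}
\E\Big[\ind_{N_i>t}\prod_{l\in I}N_l\Big]\le\epsilon .
\end{equation}
Apply Step 1 to $I\setminus\{i\}$. It then suffices to bound $\E(N_i-t/2)_+$ under $\PP_\KK^{w_-w_+}$, where $\KK=[i_-,i_+]$ is the piece containing $\EE_i$ and $w_\pm$ are its sources.

Add an independent sourceless current $\n'$ on $\EE_i$. Let $\widetilde N$ be the $V_i$-mass of the vertices connected, by the sum of the two currents, to the boundary of the annulus $\mathbb M=\{\rho_ie^{-t}\le|w-o|\le\rho_ie^t\}$. By \eqref{switch} on $\EE_i$, we have $N_i\le\E[\widetilde N\,|\,T_{i-1},T_i]$.

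The variable $\widetilde N$ depends on $\n'$ only in $\mathbb M$. By Lemmas~\ref{LEM:RC}(iii) and~\ref{LEM:cross}(c), we may let $\n'$ live on $\KK$, at the cost of a factor $2$. The vertices outside $\CC$ then contribute at most $j^Ce^{-2t}$ to $\E\widetilde N$, by \eqref{spur}. Finally, $\E(V_i(\CC)-t/2)_+\le j^Ce^{-ct}$ by Lemma~\ref{LEM:exp}. Jensen's inequality gives \eqref{trunc}.

\smallskip\noindent
\emph{Step 3: Factorisation.}
Let $N_i'=N_i\ind_{N_i\le t}$, and set
$$X=\prod_{i\le q}(1-N_i'/t),\qquad X'=\prod_{i>q}(1-N_i'/t).$$
Both lie in $[0,1]$. When we expand, the absolute values of the coefficients sum to at most $e^{2q/t}\le e^{2c_0t}$. Steps 1 and 2 therefore give
$$\E X,\ \E X'\le e^{-q/t}+Cqe^{2c_0t}\epsilon .$$
They also show that the law of $(T_0,T_{2q})$, weighted by $(1-X)(1-X')$, is within $Cqe^{2c_0t}\epsilon$ of a product $a\otimes b$, where $a=\sum_{i\le q}t^{-1}(1-1/t)^{q-i}a_i$.

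Let $\pi$ be the law of $\n_{\rm in}$ when $T_0$ is sampled from the normalisation of $a$. Let $\Pi(T_{2q})$ be the conditional law of $\n_{\rm in}$ given $T_{2q}$. For small $c_0$, we have shown that
\begin{equation}\label{TV}
\E^{oy}\|\Pi(T_{2q})-\pi\|_{\rm TV}\le j^Ce^{-c't}.
\end{equation}

\smallskip\noindent
\emph{Step 4: General $\HH$.}
The conditional law of $\n_{\rm in}$ given the current on $\EE_{2q+1}$ is still $\Pi(T_{2q})$. By Lemmas~\ref{LEM:RC}(iii) and~\ref{LEM:cross}(c), the distribution of $T_{2q}$ under $\ZZ_\HH^{oy}$ is at most twice its distribution under $\ZZ_\GG^{oy}$. The claim follows from \eqref{TV}.
\end{proof}

The first consequence is that deleting edges near a source only multiplies the field by a constant.

\begin{corollary}\label{COR:tip}
Let $u\in B(20R)$ and $R^{1/2}\le r\le Re^{-2m}$, and let $E$ be a set of edges in $B(u,3r)$. There is $Y(E)\in[0,1]$, independent of $\Lambda$, such that
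$$|G_{\HH\setminus E}(u,y)-Y(E)G_\HH(u,y)|\le\eps\,G(u,y)$$
whenever $y\in B(R^2)\setminus B(u,re^{2m})$ and $\HH\le\GG$ agrees with $\GG$ in $B(u,re^{2m})$.
\end{corollary}

\begin{proof}
Let $B=B(u,re^m)$ and $T=\{u\}\sd\partial(\n|_B)$. By Griffiths' inequality, $f=\jb{\s_u\s_T}_{B\setminus E}/\jb{\s_u\s_T}_B$ lies in $[0,1]$. Decomposing according to $T$ gives $G_{\HH\setminus E}(u,y)=\alpha\,\ZZ_\HH^{oy}[f]$, where $\alpha=\jb{W_E}_B/\jb{W_E}_\HH=1+\eps$. Take $Y(E)=\int f\,d\pi$, with $\m=m$.
\end{proof}

\begin{corollary}\label{COR:int}
Let $v\in B(R)$ and $R^{1/200}\le r\le Re^{-3m}$, and let $x_1,\dots,x_4\in B(R^2)\setminus B(v,re^{3m})$. Let $\I=\CC\cap\CC'$ under $\PP^{vx_1,vx_2}\otimes\PP^{vx_3,vx_4}$. Up to an error $\eps$ in total variation, the law of $\I\cap B(v,r)$ seen from $v$ does not depend on $v$ or on the $x_i$, and this set is independent of $\I\cap B(v,R)\setminus B(v,re^{3m})$.
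\end{corollary}

\begin{proof}
In the inner region, replace each cluster by the set of vertices connected to the sphere of radius $re^m$ around $v$. In the outer region, replace it by the set of vertices connected to $B(v,re^{2m})$. By \eqref{spur}, a vertex $w$ is added with probability at most $j^Ce^{-2m}\g(v,w)$. By Lemma~\ref{LEM:RC}(i),(iv),
\begin{equation}\label{onept}
\PP^{vx_1,vx_2}[w\in\CC]\le\sum_{i=1,2}\frac{G(v,w)G(w,x_i)}{G(v,x_i)} .
\end{equation}
Summing over $w$, we see that the intersection changes with probability at most $j^Ce^{-2m}$. Now apply Proposition~\ref{PROP:mix} to each of the four currents.
\end{proof}

\section{On the intersections of clusters}\label{SEC:int}

In this section, $\pi$ is the measure of Proposition~\ref{PROP:mix} around a vertex $v$, with $r=\ell^2$ and $\m=\log\ell$. The mixing error is then $\eps_*$. For a pair of currents, let $\CC_v$ be the set of vertices of $B(v,\ell)$ that are connected to the sphere of radius $\ell^2$ around $v$. It is a local substitute for $\CC\cap B(v,\ell)$. From now on, $o$ is a fixed vertex over the origin.

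\subsection{Size of the clumps}

Define $\bar\iota=\int\#(\CC_v\cap\CC'_v)^{-1}d\pi^{\otimes4}$.

\begin{lemma}\label{LEM:clump}
We have $\bar\iota\le3j^{-9/10}\z^{-2}$.
\end{lemma}

\begin{proof}
Fix $y$ with $|y|=R/2$, and let $\I=\CC\cap\CC'$ under two independent copies of $\PP^{oy,oy}$. Give the vertices independent exponential labels of mean $1$. Let $\ell_l=R^{1/200}e^{4lm}$ for $0\le l\le l_*$, where $l_*\asymp j/m$ is maximal with $\ell_{l_*}\le\ell$. Set
$$\psi_l(s)=\E\,e^{-s\#(\I\cap B(\ell_l))},\qquad\Psi_l(s)=\int_0^s\psi_l .$$
Thus $\psi_l(s)$ is the probability that no label in $\I\cap B(\ell_l)$ is below $s$. Likewise, $\Psi_l(s)$ is the probability that the label of $o$ is below $s$ and is minimal in this set. The function $\Psi_l$ is concave, and it decreases with $l$. By Proposition~\ref{PROP:mix}, $\bar\iota\le\Psi_{l_*}(\infty)+\eps$.

Let $D_l=B(2\ell_l)\setminus B(\ell_l)$, and let $p_l(s)$ be the probability that some label in $\I\cap D_l$ is below $s$. We claim that, for $2\le l<l_*$,
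\begin{equation}\label{pl}
p_l(s)\ge c\z^2\big(\Psi_{l-1}(s)-Cm\z^2\Psi_{l-2}(s)^2\big)-\eps .
\end{equation}
By Lemma~\ref{LEM:RC}(iv), we may replace both copies of $\PP^{oy,oy}$ by $\PP^{oy,\es}$. Decompose according to the vertex $v\in\I\cap D_l$ of minimal label. We have $\sum_{v\in D_l}\PP[v\in\I]\ge c\z^2$. Given $v\in\I$, both clusters have law $\PP^{ov,vy}$. By Corollary~\ref{COR:int}, the label of $v$ is then below $s$ and minimal in $\I\cap D_l$ with probability at least
$$\Psi_{l-1}(s)-\Psi_{l-2}(s)\,h-\eps .$$
Here $h$ is the conditional probability that $\I$ has a label below $s$ in $D=D_l\setminus B(v,\ell_{l-1})$.

To bound $h$, use Lemma~\ref{LEM:RC}(iv) to pass to the four measures $\PP^{vx,\es}\otimes\PP^{vx',\es}$ with $x,x'\in\{o,y\}$. Decompose according to the vertex $w\in\I\cap D$ of minimal label. The vertices within distance $\ell_{l-2}$ of $D^c$ contribute $\eps$. Any other $w$ is minimal in $\I\cap B(w,\ell_{l-2})$. Corollary~\ref{COR:int} gives
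$$h\le C\sum_{w\in D}G(v,w)^2\,\Psi_{l-2}(s)+\eps\le Cm\z^2\Psi_{l-2}(s)+\eps ,$$
which proves \eqref{pl}.

Let $\delta=j^{-9/10}\z^{-2}$, and suppose that $\Psi_{l_*}(\infty)>2\delta$. Define $s_l$ by $\Psi_l(s_l)=\delta$, and put $s_*=s_{l_*}$. The sequence $s_l$ is non-decreasing. Since $\psi_l(s)\le e^{-s}$, it lies in $[\delta,\log(1/\delta)]$. Hence $s_{l-1}\le2s_{l-2}$ for all but $O(\log j)$ values of $l$. For these, concavity gives $\Psi_{l-2}(s_{l-1})\le2\delta$, and \eqref{pl} gives
$$p_l(s_*)\ge p_l(s_{l-1})\ge cj^{-9/10}.$$
By Corollary~\ref{COR:int}, the sets $\I\cap D_l$ are independent up to $\eps$. Therefore
$$\delta<\int_{s_*}^\infty\psi_{l_*}\le\psi_{l_*}(s_*)\le\exp(-cj^{1/10}/m)+\eps ,$$
which is a contradiction.
\end{proof}

\subsection{Hitting a given set}

Let $\A$ be a set of vertices and $v\in\A\cap B(20R)$. Set $\iota_v(\A)=1$ if $\#(\A\cap B(v,\ell))>\kappa\ell^3$. Otherwise, set
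$$\iota_v(\A)=\int\#(\A\cap\CC_v)^{-1}d\pi^{\otimes2}.$$
If $v\in\CC$, let $f_v=\#(\A\cap\CC\cap B(v,\ell))^{-1}$. Note that
\begin{equation}\label{partition}
\ind_{\CC\cap\A\ne\es}\le\sum_{v\in\A\cap\CC}f_v .
\end{equation}

\begin{lemma}\label{LEM:hit}
Let $x,y\in B(R^2)\setminus B(v,\ell^3)$, and let $\HH\le\GG$ agree with $\GG$ in $B(v,\ell^3)$. Then
$$\ZZ_\HH^{xv,vy}[f_v]\le\iota_v(\A)\,G_\HH(x,v)G_\HH(v,y)+\eps_*G(x,v)G(v,y).$$
If $(\A',v')$ is a second such pair and $|v-v'|\ge R$, then $\E^{vv',vv'}[f_vf_{v'}]\le\iota_v(\A)\iota_{v'}(\A')+\eps_*$.
\end{lemma}

\begin{proof}
If $\#(\A\cap B(v,\ell))>\kappa\ell^3$, use $f_v\le1$. Otherwise, \eqref{spur} shows that $f_v=\#(\A\cap\CC_v)^{-1}$ except with probability $j^C/\ell$. This is a function of the currents in $B(v,\ell^2)$, so Proposition~\ref{PROP:mix} applies to each current. For the second bound, do this at $v$ and then at $v'$.
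\end{proof}

Let $r_*=Re^{-40m}$.

\begin{definition}
A set $\A$ is \emph{good} if $\#(\A\cap B(3R))\le\kappa R^2j$ and, for every $u\in B(2R)$,
$$\sum_{v\in\A\cap B(3R)\setminus B(u,r_*)}\iota_v(\A)\,\frac{\z}{\kappa|v-u|^2}\le\eta .$$
\end{definition}

\begin{lemma}\label{LEM:good}
If $10R\le|y|\le R^{3/2}$, then $\PP^{oy,\es}[\CC\text{ is not good}]\le\eps$.
\end{lemma}

\begin{proof}
We first prove a law of large numbers: for every $U\subset B(3R)$,
\begin{equation}\label{LLN}
\E\Big|\sum_{v\in\CC\cap U}\big(\iota_v(\CC)-\bar\iota\big)\Big|\le\eps_*\kappa R^2 .
\end{equation}
As $\PP[v\in\CC]\le Cj\g(o,v)$, we may assume that $U$ avoids $B(\ell^5)$. Given $v\in\CC$, the currents have law $\PP^{ov,vy}$. Let
$$\chi_v=\int\#(\CC_v\cap\CC'_v)^{-1}d\pi^{\otimes2}(\CC'_v)-\bar\iota .$$
This is a function of the currents in $B(v,\ell^2)$, and it has mean zero under $\pi^{\otimes2}$.

We have $\E^{ov,vy}|\iota_v(\CC)-\bar\iota-\chi_v|\le\eps_*$. To see this, replace $\pi^{\otimes2}$ by an independent copy of the currents, at a cost $\eps_*$. By \eqref{onept} and \eqref{spur}, both $\#(\CC\cap B(v,\ell))>\kappa\ell^3$ and $(\CC_v\setminus\CC)\cap\CC'_v\ne\es$ have probability at most $j^C/\ell$.

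It remains to bound $X=\sum_{v\in\CC\cap U}\chi_v$. Let $h(x)$ be $x/(\kappa R)$ truncated to $[-1,1]$. Then
$$\E|X|\le\kappa R+\sum_{v\in U}\PP[v\in\CC]\,\E^{ov,vy}[\chi_vh(X)].$$
Let $X_v$ be the sum of $\chi_w$ over the $w\in U\setminus B(v,\ell^4)$ that are connected to $B(v,\ell^3)$. By \eqref{onept} and \eqref{spur}, $\E^{ov,vy}|X-X_v|\le\kappa\ell^9$. By Proposition~\ref{PROP:mix}, $|\E^{ov,vy}[\chi_vh(X_v)]|\le\eps_*$. This proves \eqref{LLN}.

There are $e^{Cm}$ dyadic cubes of side $\rho\in[r_*,8R]$ which meet $B(3R)$. Apply Lemma~\ref{LEM:exp} and \eqref{LLN} to their intersections $U$ with $B(3R)$. With probability $1-\eps$, all of them satisfy $\#(\CC\cap U)\le m^2\kappa\z\rho^2$ and
$$\sum_{v\in\CC\cap U}\iota_v(\CC)\le(\bar\iota\,m^2\z+\eps_*)\,\kappa\rho^2 .$$
Summing over the $O(m)$ dyadic distances from $u$, the sum in the definition is at most $Cm^3\z^2\bar\iota+\eps$. By Lemma~\ref{LEM:clump}, this is at most $\eta$.
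\end{proof}

\section{Mean value property}\label{SEC:MV}

In this section, we prove Proposition~\ref{PROP:MV}. Let $\theta$ be the reflection in $\{x_1=5R\}$, and take $\Lambda$ invariant under $\theta$. A prime denotes the image under $\theta$. On functions of the spins in $B(4R)$, the form $(F_1,F_2)=\jb{F_1\,\theta F_2}_\GG$ is positive semi-definite. Let $\|\cdot\|$ be its seminorm, and put $\Gamma=\z/(\kappa R^2)$. Then $\|\s_v\|^2\le C\Gamma$ for $v\in B(3R)$.

\subsection{The stopped backbone}

We use the backbone exploration of \cite{Aiz}. Order the edges. Starting from $o$, examine in order the unexamined edges at the present vertex, and cross the first one on which the current is odd. For an initial piece $\gamma$ of this walk, let $u$ be its endpoint and $\bar\gamma$ the set of examined edges. The currents with sources $o\sd T$ whose walk starts with $\gamma$ have $\ZZ$-weight $\varpi_0(\gamma)\jb{\s_u\s_T}_{\GG\setminus\bar\gamma}$, where
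$$\varpi_0(\gamma)=\prod_{e\in\gamma}\tanh J_e\Big/\Big\langle\prod_{e\in\bar\gamma}(1+\s_e\tanh J_e)\Big\rangle_{\GG\setminus\bar\gamma}.$$
The pieces ending with a given step from $e^-$ to $e^+$ define disjoint events. Taking $T=\{e^+\}$, we see that their total $\varpi_0$-weight is at most
\begin{equation}\label{laststep}
\ZZ^{oe^+}[\n_e\text{ odd}]\le J_eG(o,e^-).
\end{equation}

Let $\tau=j^6R^{-2}$. After each step along a bond of $B(2R)\setminus B(R)$, stop with probability $\tau$. Stop in any case on leaving $B(3R/2)$. Let $\varpi(\gamma)$ be $\varpi_0(\gamma)$ times the probability of stopping exactly at $\gamma$. Set $O_E=\s_uW_E/\jb{W_E}$. If $T$ lies outside $B(2R)$, the walk cannot get stuck before it is stopped. Therefore
\begin{equation}\label{identity}
\jb{\s_oF}=\sum_\gamma\varpi(\gamma)\jb{O_{\bar\gamma}F}
\end{equation}
for every function $F$ of the spins outside $B(2R)$.

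Multiply the couplings of the bonds in the shell by $1-\tau$. Each $\tanh J_e$ then decreases by at most this factor, and the denominator of $\varpi_0$ decreases. By \eqref{laststep} in the modified graph and \eqref{massive}, the pieces leaving $B(3R/2)$ have total $\varpi$-weight at most $e^{-cj^2}$. By \eqref{laststep} again,
\begin{equation}\label{total}
\sum_\gamma\varpi(\gamma)\le Cj^6 .
\end{equation}

Call $\gamma$ \emph{good} if it stays in $B(3R/2)$ and is contained in a good set. Call it \emph{bad} otherwise. The walk lies in $\CC$, so Lemma~\ref{LEM:good} gives
\begin{equation}\label{bad}
\sum_{\gamma\text{ bad}}\varpi(\gamma)G_{\GG\setminus\bar\gamma}(u,y)\le\eps\,G(o,y),\qquad10R\le|y|\le R^{3/2}.
\end{equation}
All inner products between the $O_{\bar\gamma}$ are non-negative. By \eqref{identity}, and \eqref{bad} with $y=o'$,
\begin{equation}\label{badnorm}
\Big\|\sum_{\gamma\text{ bad}}\varpi(\gamma)O_{\bar\gamma}\Big\|^2\le\sum_{\gamma\text{ bad}}\varpi(\gamma)\,(O_{\bar\gamma},\s_o)\le\eps\Gamma .
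\end{equation}

\subsection{Removing the explored path}

Fix a good $\gamma$ and a good set $\A\supset\gamma$, and put $E=\bar\gamma$. For $1\le k\le10$, let $r_k=Re^{-3km}$. By the pigeonhole principle, choose $\tilde r_k\in[r_k,2r_k]$ and $\tilde R\in[2R,3R]$ so that at most $\kappa R^{3/2}$ vertices of
$$\A_k=\A\cap B(\tilde R)\setminus B(u,\tilde r_k)$$
lie within distance $2\ell^3$ of the two bounding spheres. Set $\nu_v=1$ for these vertices, and $\nu_v=\iota_v(\A)=\iota_v(\A_k)$ for the other vertices of $\A_k$. Since $\A$ is good,
\begin{equation}\label{nu}
\sum_{v\in\A_k}\nu_v\big(G(u,v)+G(u',v)+\Gamma\big)\le C\eta .
\end{equation}

Let $E_k$ be the set of edges of $E$ with no endpoint in $\A_k$. As $\gamma$ covers $E$, we have $E_{k+1}\subset E_k\subset B(u,3r_k)$. Let $Y_k=Y(E_k)$ be given by Corollary~\ref{COR:tip}. By Griffiths' inequality and that corollary,
\begin{equation}\label{tipbound}
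G_{\GG\setminus E_k}(u,v)\le G_{\GG\setminus E_{k+1}}(u,v)\le(Y_{k+1}+\eps)G(u,v)
\end{equation}
for $v\in B(R^2)\setminus B(u,r_k)$.

Fix $y$ with $|y|=R^{3/2}$. By \eqref{Greg}, $G(v,y)=(1+\eps)G(o,y)$ on $B(3R)$. Combining Lemma~\ref{LEM:RC}(i),(ii), \eqref{partition} for $\A_k$, Lemma~\ref{LEM:hit}, \eqref{nu}, and \eqref{tipbound}, we obtain
\begin{equation}\label{first}
0\le G_{\GG\setminus E_k}(u,y)-G_{\GG\setminus E}(u,y)\le(C\eta Y_{k+1}+\eps)G(o,y),\qquad k\le9 .
\end{equation}
The next lemma shows that the \emph{norm} of the error is just as small.

\begin{lemma}\label{LEM:two}
We have $\|O_E-Y_1\s_u\|^2\le(C\eta^2Y_2^2+\eps)\Gamma$.
\end{lemma}

\begin{proof}
For $F_1,F_2\subset E$,
$$(O_{F_1},O_{F_2})=\alpha(F_1,F_2')\,G_{\GG\setminus(F_1\cup F_2')}(u,u').$$
Let $\HH=\GG\setminus(E_1\cup E_1')$. Applying Corollary~\ref{COR:tip} twice gives $G_\HH(u,u')=(Y_1^2+\eps)G(u,u')$. Moreover, $\alpha(E_1,E_1')=1+\eps$ by Lemma~\ref{LEM:cross}(c). Expanding the square, we get $\|O_{E_1}-Y_1\s_u\|^2\le\eps\Gamma$.

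Let $F=E\setminus E_1$. Since $1\le\alpha(F_1,F_2')\le\alpha(E,E')$,
\begin{equation}\label{split}
\|O_E-O_{E_1}\|^2\le\Delta+2\big(\alpha(E,E')-1\big)G_\HH(u,u'),
\end{equation}
where
$$\Delta=\big(G_\HH-G_{\HH\setminus F'}\big)(u,u')-\big(G_{\HH\setminus F}-G_{\HH\setminus(F\cup F')}\big)(u,u').$$

We start with the last term of \eqref{split}. The set $\A_1\cup B(u,3r_1)$ covers $E$. By Lemma~\ref{LEM:cross}(c), the ball $B(u,3r_1)$ is connected to $B(u,R)^c$ with probability $\eps$. By \eqref{partition}, \eqref{switch}, Lemma~\ref{LEM:hit}, and \eqref{nu},
$$\PP^{\es,\es}[\A_1\lr\A_1']\le\sum_{v\in\A_1}\sum_{w\in\A_1'}G(v,w)^2(\nu_v\nu_w+\eps_*)\le C\eta^2 .$$
Lemma~\ref{LEM:RC}(iii) gives $\alpha(E,E')-1\le C\eta^2$. As $Y_1\le Y_2+\eps$, this term obeys the required bound.

We only need an upper bound on $\Delta$. Let $\HH_s$ be $\HH$ with the couplings on $F'$ multiplied by $s$. By Lemma~\ref{LEM:RC}(v), the two differences in $\Delta$ count pivotal edges in $\HH_s$ and in $\HH_s\setminus F$, respectively. By Lemma~\ref{LEM:RC}(ii), a cluster avoiding $\A_1$ has at least as much weight in the second graph as in the first. Hence
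$$\Delta\le\int_0^1\sum_{e\in F'}\ZZ_{\HH_s}^{uu',\es}\big[e\text{ pivotal},\ \CC\cap\A_1\ne\es\big]\frac{ds}s .$$

Deleting $e$ splits $\CC$ into two clusters. Write $\{x,\bar x\}=\{u,u'\}$, where the cluster of $\bar x$ meets $\A_1$. Condition on the cluster $\cK$ of $x$, as in Lemma~\ref{LEM:RC}(v), and let $e^+$ be the endpoint of $e$ outside $\cK$. By \eqref{partition} and Lemma~\ref{LEM:hit} in $\HH_s\setminus\cK$, the other cluster meets $\A_1$ with weight at most
$$\sum_{v\in\A_1}\nu_v\,G_{\HH_s\setminus\cK}(e^+,v)\,G_\HH(v,\bar x)+\sum_{v\in\A_1}\big(\eps_*+\ind_{\cK\cap B(v,2\ell^3)\ne\es}\big)G(e^+,v)G(v,\bar x).$$

Consider the second sum. After integrating over $\cK$ with Lemma~\ref{LEM:cross}(a), each pair $(e,v)$ contributes at most $\eps_*J_e(\kappa r_*^2)^{-3}$. Both $\sum_{e\in F'}J_e$ and $\#\A_1$ are at most $C\kappa R^2j$, so the total is $\eps_*\Gamma$.

In the first sum, summing over $\cK$ and $e$ gives at most $s\,\partial_sG_{\HH_s}(x,v)$, by Lemma~\ref{LEM:RC}(v). Therefore
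$$\Delta\le\sum_{x\in\{u,u'\}}\sum_{v\in\A_1}\nu_v\,\big(G_\HH-G_{\HH\setminus F'}\big)(x,v)\,G_\HH(v,\bar x)+\eps\Gamma .$$
We now use Lemmas~\ref{LEM:RC}(ii) and~\ref{LEM:hit} once more, for the set $\A_1'$:
$$\Delta\le\sum_{x\in\{u,u'\}}\sum_{v\in\A_1}\sum_{w\in\A_1'}G_\HH(x,w)\,\nu_w\,G(w,v)\,\nu_v\,G_\HH(v,\bar x)+\eps\Gamma .$$
Here $G(w,v)\le C\Gamma$. By \eqref{tipbound} and \eqref{nu}, we conclude that $\Delta\le(C\eta^2Y_2^2+\eps)\Gamma$.
\end{proof}

\subsection{Proof of Proposition~\ref{PROP:MV}}

Let $y_k=\sum_{\gamma\text{ good}}\varpi(\gamma)Y_k$. Take $F=\s_y$ in \eqref{identity}, with $|y|=R^{3/2}$. By \eqref{total}, \eqref{bad}, \eqref{first}, and Corollary~\ref{COR:tip},
$$|y_k-1|\le C\eta\,y_{k+1}+\eps,\qquad k\le9 .$$
Since $y_{10}\le Cj^6$ and $\eta^8j^6\to0$, we get $y_2\le2$ and $|y_1-1|\le C\eta$.

Let $\p_0(x)$ be the sum of $\varpi(\gamma)Y_1/y_1$ over the good $\gamma$ ending over the site $x$. This is a probability measure on $\{R\le|x|\le2R\}$. By \eqref{identity}, \eqref{total}, \eqref{badnorm},  Lemma~\ref{LEM:two}, and the triangle inequality,
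$$\Big\|\s_o-\sum_{\gamma\text{ good}}\varpi(\gamma)\frac{Y_1}{y_1}\s_u\Big\|\le C\eta\,\Gamma^{1/2}.$$
By \eqref{approx}, the measure $\mu=\delta_0-\p_0$ therefore satisfies
\begin{equation}\label{MV}
\sum_{x,y}\mu(x)\mu(y)S(x-\theta y)\le C\eta^2\z R^{-2}.
\end{equation}

The same argument applies to each of the eight hyperplanes $\{x_i=\pm5R\}$, with its own box $\Lambda$ and a common $\kappa$. The box enters $\p_0$ only through the factor $\jb{W_{\bar\gamma}}$ in $\varpi(\gamma)$. By Lemmas~\ref{LEM:RC}(iii) and~\ref{LEM:cross}(c), changing the box multiplies this factor by $1+\eps$. Hence one measure $\p_0$ satisfies \eqref{MV} for all eight reflections, and so do its images under the lattice symmetries fixing $0$.

The left-hand side of \eqref{MV} is convex in $\mu$, so the average $\p$ of these images satisfies \eqref{MV} as well. For symmetric $\p$, that left-hand side equals $K(10Re_1)$. \qed

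\section{Proofs of the main results}\label{SEC:proof}

\subsection{Positivity of the flux}

With $\varrho$ as in \eqref{flux}, let $\zeta(r)=\varrho([0,1/r])$. Then
$$e^{-1}\zeta(t)\le\Phi(t)\le\zeta(r)+\Phi(0)e^{-t/r}.$$
Together with \eqref{known} and Lemma~\ref{LEM:flux}, this gives $\zeta(r)\ge c/\log r$ and $Q(r^3)\le C\zeta(r)$ for large $r$.

\begin{lemma}\label{LEM:step}
Let $M_0\ge1$, let $R$ be large depending on $M_0$, and suppose that $\zeta(R^{1/1600})\le M_0\zeta(8R)$. Then $R$ is $M$-regular with $\z=\zeta(8R)$ and $M=M(M_0)$, and
$$\zeta(8R)-\zeta(16R)\le C(M_0)(\log R)^{-\frac65}\,\zeta(8R).$$
\end{lemma}

\begin{proof}
The upper bound in \eqref{regular} follows from $Q(r^3)\le C\zeta(r)$. For the lower bound, take $t=4|x|\le4R$ and a large constant $a$ in Lemma~\ref{LEM:flux}. Then use $\Phi(2t)\ge\z/e$ and $S(x)\ge S(te_1)$.

Let $\p$ and $K$ be given by Proposition~\ref{PROP:MV}, and let $\eta=(\log R)^{-4/5}$. By symmetry and reflection positivity,
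\begin{equation}\label{Ksmall}
|K(x)|\le C\eta^2\z R^{-2},\qquad|S(x)-\p*S(x)|\le C\eta\,\z R^{-2},\qquad|x|\ge10R .
\end{equation}
The average of the translations by $(\pm a_1,\dots,\pm a_4)$ is $\prod_i(1+\frac12D_{a_ie_i})$. As $\p$ is a symmetric probability measure, Lemma~\ref{LEM:der} for $S$ also gives $|K(x)|\le C\z R^2|x|^{-4}$ for $|x|\ge CR$. Now apply Lemma~\ref{LEM:der} to $K$. With $t_0=C_0R$ and $C_0$ a large integer,
$$\sum_{x_\perp}|D_{Re_1}K(t_0,x_\perp)|\le C\z\sum_{x_\perp}\frac{R^2}{|x|^2}\min\Big(\frac{\eta^2}{R^2},\frac{R^2}{|x|^4}\Big)\le C\eta^{3/2}\z R .$$

On the other hand, \eqref{flux} gives
$$\sum_{x_\perp}D_{Re_1}K(t_0,x_\perp)=\int\Big(\sum_a\p(a)\big(\cosh(\xi a_1)-1\big)\Big)^2\,\frac{2\cosh(R\xi)-2}{1-e^{-\xi}}\,e^{-t_0\xi}\,d\varrho(\xi).$$
The integrand is non-negative. Since $\sum_a\p(a)a_1^2\ge R^2/4$, it is at least $cR$ for $\frac1{16R}<\xi\le\frac1{8R}$. The lemma follows.
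\end{proof}

\begin{proposition}\label{PROP:pole}
We have $\varrho(\{0\})>0$.
\end{proposition}

\begin{proof}
Let $t_n=2^{2000^n}$ and $M_1=2000^2$. Since $\zeta(t_n)\ge c\,2000^{-n}$, we have $\zeta(t_{n-1})\le M_1\zeta(t_n)$ for infinitely many $n$. Fix such an $n$, large enough. We show by induction that $\zeta(2^kt_n)\ge\frac12\zeta(t_n)$ for all $k\ge0$.

Suppose that this holds up to $k$. Then Lemma~\ref{LEM:step} applies with $M_0=2M_1$ to $R=2^it_n/8$ for each $i\le k$. Therefore
$$\zeta(2^{k+1}t_n)\ge\zeta(t_n)\prod_{i\ge0}\Big(1-C\big(\log(2^it_n)\big)^{-6/5}\Big)\ge\tfrac12\zeta(t_n).$$
Letting $k\to\infty$ proves the claim.
\end{proof}

\subsection{Identification of the limit}

\begin{proof}[Proof of Theorem~\ref{THM:main}]
By Proposition~\ref{PROP:pole}, Lemma~\ref{LEM:step} applies to all large $R$ with $M_0=2$. Thus \eqref{Ksmall} holds for all large $R$.

By \eqref{known} and Lemma~\ref{LEM:der}, every subsequence of $n^2S(\lfloor nx\rfloor)$ has a further subsequence that converges locally uniformly on $\R^4\setminus\{0\}$. Its limit $s$ is continuous, and $0\le s\le C|x|^{-2}$.

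Given $r>0$, pass to the limit in \eqref{Ksmall} with $R=\lfloor rn\rfloor$. We find a symmetric probability measure $\p^r$ on $\{r\le|x|\le2r\}$ such that $\p^r*s=s$ for $|x|>10r$. For $f\in C_c^\infty(\R^4\setminus\{0\})$, symmetry and Taylor's formula give
$$\frac{\p^r*f-f}{\int x_1^2\,d\p^r}\longrightarrow\frac12\Delta f$$
uniformly as $r\to0$. Hence $s$ is harmonic away from the origin. The bound on $s$ then forces $s=A|x|_2^{-2}$ for some $A\ge0$.

By Lemma~\ref{LEM:der} and dominated convergence,
$$\varrho(\{0\})=\lim_{n\to\infty}\frac1n\sum_{t=n}^{2n-1}\Phi(t)=A\int_{\R^3}\Big(\frac1{1+|y|_2^2}-\frac1{4+|y|_2^2}\Big)dy=2\pi^2A .$$
Thus $A$ is positive and does not depend on the subsequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:GFF}]
By Theorem~\ref{THM:main}, the variance of $n^{-4}\sum_xf(x)u_n(x)$ converges to
$$\beta_cA\iint\frac{f(x)f(y)}{|x-y|_2^2}\,dx\,dy=4\pi^2\beta_cA\,\jb{f,(-\Delta)^{-1}f}_{L^2}.$$
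Likewise, the variance $\Sigma_n$ of $\sum_{|x|\le n}\phi_x$ is asymptotic to a positive multiple of $n^6$. By \cite[Theorem~1.2]{ADC}, every subsequential limit of the fields $\Sigma_n^{-1/2}\sum_xf(x/n)\phi_x$ whose two-point function vanishes at infinity is Gaussian. This condition holds here. The fourth moments are bounded by Lebowitz' inequality, so the variance passes to the limit. All limit points therefore coincide with the stated Gaussian.
\end{proof}

\begin{thebibliography}{OTTW}

\bibitem[Aiz]{Aiz} M.~Aizenman, \emph{Geometric analysis of $\varphi^4$ fields and Ising models. Parts I and II}, Comm. Math. Phys. 86 (1982), 1--48.

\bibitem[ADC]{ADC} M.~Aizenman, H.~Duminil-Copin, \emph{Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models}, Ann. of Math. 194 (2021), 163--235; corrigendum, 199 (2024), 479.

\bibitem[AG]{AG} M.~Aizenman, R.~Graham, \emph{On the renormalized coupling constant and the susceptibility in $\phi^4_4$ field theory and the Ising model in four dimensions}, Nuclear Phys. B 225 (1983), 261--288.

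\bibitem[BBS]{BBS} R.~Bauerschmidt, D.~Brydges, G.~Slade, \emph{Scaling limits and critical behaviour of the 4-dimensional $n$-component $|\varphi|^4$ spin model}, J. Stat. Phys. 157 (2014), 692--742.

\bibitem[BHH]{BHH} D.~Brydges, T.~Helmuth, M.~Holmes, \emph{The continuous-time lace expansion}, arXiv:1905.09605.

\bibitem[DP]{DP} H.~Duminil-Copin, R.~Panis, \emph{New lower bounds for the (near) critical Ising and $\varphi^4$ models' two-point functions}, Comm. Math. Phys. 406 (2025).

\bibitem[FMRS]{FMRS} J.~Feldman, J.~Magnen, V.~Rivasseau, R.~S\'en\'eor, \emph{Construction and Borel summability of infrared $\Phi^4_4$ by a phase space expansion}, Comm. Math. Phys. 109 (1987), 437--480.

\bibitem[Fro]{Fro} J.~Fr\"ohlich, \emph{On the triviality of $\lambda\varphi^4_d$ theories and the approach to the critical point in $d\ge4$ dimensions}, Nuclear Phys. B 200 (1982), 281--296.

\bibitem[FILS]{FILS} J.~Fr\"ohlich, R.~Israel, E.~Lieb, B.~Simon, \emph{Phase transitions and reflection positivity. I}, Comm. Math. Phys. 62 (1978), 1--34.

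\bibitem[FSS]{FSS} J.~Fr\"ohlich, B.~Simon, T.~Spencer, \emph{Infrared bounds, phase transitions and continuous symmetry breaking}, Comm. Math. Phys. 50 (1976), 79--95.

\bibitem[GK]{GK} K.~Gaw\c{e}dzki, A.~Kupiainen, \emph{Massless lattice $\varphi^4_4$ theory: rigorous control of a renormalizable asymptotically free model}, Comm. Math. Phys. 99 (1985), 197--252.

\bibitem[Law]{Law} G.~Lawler, \emph{Intersections of random walks}, Birkh\"auser, 1991.

\bibitem[Leb]{Leb} J.~Lebowitz, \emph{GHS and other inequalities}, Comm. Math. Phys. 35 (1974), 87--92.

\bibitem[Lie]{Lieb} E.~Lieb, \emph{A refinement of Simon's correlation inequality}, Comm. Math. Phys. 77 (1980), 127--135.

\bibitem[MMS]{MMS} A.~Messager, S.~Miracle-Sol\'e, \emph{Correlation functions and boundary conditions in the Ising ferromagnet}, J. Stat. Phys. 17 (1977), 245--262.

\bibitem[Num]{Num} E.~Nummelin, \emph{A splitting technique for Harris recurrent Markov chains}, Z. Wahrsch. Verw. Gebiete 43 (1978), 309--318.

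\bibitem[OTTW]{OTTW} T.~Oh, L.~Tolomeo, N.~Tzvetkov, Y.~Wang, \emph{Radial $\Phi^4$ models in supercritical regimes}, arXiv:2610.31267.

\bibitem[Pan]{Pan} R.~Panis, \emph{Triviality of the scaling limits of critical Ising and $\varphi^4$ models with effective dimension at least four}, arXiv:2309.05797.

\bibitem[Sak]{Sak} A.~Sakai, \emph{Application of the lace expansion to the $\varphi^4$ model}, arXiv:1403.5714.

\bibitem[SG]{SG} B.~Simon, R.~Griffiths, \emph{The $(\phi^4)_2$ field theory as a classical Ising model}, Comm. Math. Phys. 33 (1973), 145--164.

\bibitem[ST]{ST} G.~Slade, A.~Tomberg, \emph{Critical correlation functions for the 4-dimensional weakly self-avoiding walk and $n$-component $|\varphi|^4$ model}, arXiv:1412.2668.

\end{thebibliography}

\end{document}
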